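\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{dfn}{Definition}
\newtheorem{rem}{Remark}
\newtheorem*{nota}{Notation}
\newtheorem*{kush}{Kushnirenko's Problem}
\newtheorem*{meander}{Novikov and Yakovenko's Meandering Theorem}
\newtheorem*{skoda}{Lelong--Skoda Monotonicity Theorem}
\newtheorem*{siegel}{Siegel's Lemma}
\newtheorem*{schottky}{Schottky's Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\qed}{$\blacksquare$}

\begin{document}

\title[Roots Along Fewnomial Curves and Trajectories]{Counting Isolated Roots Along Fewnomial Curves and Trajectories: A Singly Exponential Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

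\begin{abstract}
We prove that a polynomial has at most $(pd)^{O(p)}$ isolated roots per unit of time along a trajectory of a polynomial vector field, when the trajectory and the coefficients are bounded by $1$. Here $d$ is the degree and $p$ counts the variables and monomial terms. This replaces a tower of exponentials due to Novikov and Yakovenko, and for $d\geq p$ it is sharp up to the constant in the exponent. We deduce that, for fixed $n$, an $n\times n$ fewnomial system with $m$ real exponent vectors has at most $2^{O(m\log m)}$ isolated positive roots, apart from roots where a monomial is doubly exponentially large or small, or where the Jacobian is doubly exponentially close to corank $2$. The bounds of Khovanskii and of Bihan and Sottile are $2^{\Theta(m^2)}$. We give no new bound for the excluded roots.
\end{abstract}

\maketitle

\section{Introduction}
Descartes' Rule of Signs bounds the number of positive roots of a univariate polynomial by a linear function of its number of terms. For systems of equations, Khovanskii's theorem \cite{few} gives a bound exponential in the {\bf square} of the number of terms. The square comes from the method: monomials are eliminated one at a time by Rolle's Theorem, and each elimination doubles a degree. In this paper we count roots by a method which avoids the doubling.

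\begin{nota}
For $a\in\R^n$ and $x$ in the positive orthant $\R^n_+$, put $x^a:=x_1^{a_1}\cdots x_n^{a_n}$. An {\bf $n\times n$ fewnomial system with $m$ exponent vectors} is a tuple $F=(f_1,\ldots,f_n)$ of nonzero functions $f_i=\sum_{j=1}^m c_{ij}x^{a_j}$, where $c_{ij}\in\R$ and the $a_j\in\R^n$ are distinct. We write $\cK'(n,m)$ for the largest number of non-degenerate roots of such an $F$ in $\R^n_+$. The symbol $|\cdot|$ denotes the Euclidean norm, and all $O$-constants are absolute unless we fix $n$. \qed
\end{nota}

\begin{kush}
How fast does $\cK'(n,m)$ grow with $m$ when $n$ is fixed? In particular, is the growth polynomial? \qed
\end{kush}

Li, Rojas, and Wang \cite{lrw} treated a trinomial and an $m$-nomial in the plane by parametrizing the first curve and counting the roots of the second function along it. Their curve is smooth, and the difficulty is that the second function may nearly vanish on all of it. We resolve this difficulty, at singly exponential cost, on the smooth part of an {\bf arbitrary} fewnomial curve inside a box.

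\begin{dfn}
Call $F$ {\bf normalized} if each $a_j$ has $\ell^1$-norm at most $1$. For $\zeta\in\R^n_+$, let $\sigma(\zeta)$ be the largest absolute value of an $(n-1)\times(n-1)$ minor of
\[ \left[\frac{\zeta_l\,\partial_l f_i(\zeta)}{\max_j|c_{ij}\zeta^{a_j}|}\right]_{1\leq i,l\leq n}. \]
A root $\zeta$ is {\bf $T$-moderate} if $\zeta\in[e^{-T},e^T]^n$ and $\sigma(\zeta)\geq e^{-T}$. \qed
\end{dfn}

\begin{thm}\label{thm:few}
Let $n\geq2$ and $T\geq 2$. A normalized $n\times n$ fewnomial system with $m$ exponent vectors has at most $(nm)^{O(nm)}\,T^{O(n)}$ isolated $T$-moderate roots. In particular, for fixed $n$ and $T=m^m$ there are at most $2^{O(m\log m)}$ such roots.
\end{thm}

\begin{rem}
Normalization is only a choice of coordinates. Divide by a monomial so that $a_1=0$. If there is an isolated root then the $a_j$ span $\R^n$. Choose $n$ of them with largest absolute determinant, and send these to $\frac1n$ times the standard basis by a monomial change of variables. The new system is normalized by Cramer's Rule, and the box contains every point at which all the monomials lie in $[e^{-T/n},e^{T/n}]$. $\diamond$
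\end{rem}

\begin{rem}
Nothing is assumed about the Jacobian {\bf determinant}, so moderate roots may be degenerate or arbitrarily close together. The condition on $\sigma$ can hold automatically. For example, let $n=2$ and $f_1=1-\sum c_jx^{a_j}$, where $c_j>0$ and the coordinates of each $a_j$ in this sum add up to at least $2e^{-T}$. Then $\sigma\geq e^{-T}$ at every root, whatever $f_2$ is. The trinomial $1-x_1-x_2$ of \cite{lrw} is the first such example. $\diamond$
\end{rem}

\begin{rem}
Every non-degenerate root is $T$-moderate for some $T$, but we have no a priori bound on this $T$. Theorem \ref{thm:few} therefore falls short of a new bound for $\cK'(n,m)$ itself, and Kushnirenko's Problem remains open. $\diamond$
\end{rem}

Theorem \ref{thm:few} follows from our main result, which concerns all curves defined by polynomial differential equations. Unlike Khovanskii's theory, it does not require the equations to be triangular.

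\begin{thm}\label{thm:ode}
Let $d\geq2$ and $R\geq3$. Let $v_1,\ldots,v_N,h\in\Z[y_1,\ldots,y_N]$ have degree at most $d$ and coefficients of absolute value at most $R$. Let $\Phi_t$ be the flow of $v:=\sum v_i\partial_i$, and let $y^0\in\C^N$. Assume that $\Phi_t(y)$ is holomorphic, with $|\Phi_t(y)|\leq R$, for complex $(t,y)$ with $|t|\leq2$ and $|y-y^0|\leq 1/R$. Then $t\mapsto h(\Phi_t(y^0))$ either vanishes identically or has at most
\[ (Nd)^{O(N)}\log R \]
roots in the disc $|t|\leq1$, counted with multiplicity.
\end{thm}

The point $y^0$ is arbitrary, so non-integral coefficients can be treated as extra variables.

\begin{cor}\label{cor:sparse}
Let $v_1,\ldots,v_N,h\in\C[y_1,\ldots,y_N]$ have degree at most $d$, coefficients of absolute value at most $1$, and $m$ monomial terms altogether. Put $p:=N+m$. Let $\gamma$ be a trajectory of $v$ which stays in the unit polydisc during $[0,T]$. Then $h\circ\gamma$ either vanishes identically or has at most $(1+T)(pd)^{O(p)}$ roots in $[0,T]$, counted with multiplicity.
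\end{cor}

\begin{rem}
Consider $\dot y_1=1$, $\dot y_{i+1}=y_i^d$, and $h=y_N$. On the trajectory through the origin, $h$ has a root of multiplicity $1+d+\cdots+d^{N-1}$. So the exponents in theorem \ref{thm:ode} and corollary \ref{cor:sparse} must be at least linear in $N$ and $p$. The functions $\sin\omega t$ show that the factors $\log R$ and $T$ are also needed. $\diamond$
\end{rem}

\subsection{Important Related Results}\mbox{}\\
Khovanskii proved $\cK'(n,m)\leq(n+1)^m2^{m(m-1)/2}$ \cite{few}. With $k:=m-n-1$, Bihan and Sottile lowered this to $\frac{e^2+3}{4}2^{k(k-1)/2}n^k$ \cite{bs}, and M.\ Wang and J.\ Wang recently replaced the leading constant by $\frac32$ \cite{ww}. In the other direction, $\cK'(n,m)\geq\binom{n+k}{n}$ \cite{bihan,ww}. For a trinomial and an $m$-nomial, Koiran, Portier, and Tavenas used Wronskians to improve the bound $2^m-2$ of \cite{lrw} to $O(m^3)$ \cite{kpt}. Their Wronskians reduce to univariate polynomials of low degree, which is no longer so on a general fewnomial curve. The quadratic exponent is also believed to be excessive for general Pfaffian functions \cite{sharp}.

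The closest predecessor of theorem \ref{thm:ode} is the following.

\begin{meander}
(See \cite{ny}.) Consider a polynomial vector field and a hypersurface in $\R^N$, of degree at most $d$ and with coefficients bounded by $R$. A piece of trajectory of size at most $R$ in space and time has at most $(2+R)^{B(N,d)}$ isolated intersections with the hypersurface, where $B$ is an explicit tower of exponentials. \qed
\end{meander}

Binyamini obtained effective bounds for Noetherian functions of several variables, again growing very quickly with the dimension \cite{density,logn}. Binyamini and Salant study the growth of the root count with the degree of $h$ \cite{salant}. Singly exponential dependence on the dimension was known for the multiplicity of {\bf one} root, by work of Gabrielov \cite{gab} and of Gabrielov and Khovanskii \cite{gk}. Theorem \ref{thm:ode} gives a bound of this size for all the roots in a disc of fixed radius.

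Several of our tools are borrowed. Controlling a family of power series by its first few coefficients is an idea of Bautin, made quantitative by Fran\c{c}oise and Yomdin \cite{fy}. Turning coefficients into variables in order to gain integrality comes from \cite{ny}. The factorization used in lemma \ref{lemma:wr} is P\'olya's \cite{polya}.

\subsection{Organization of the Proofs}\mbox{}\\
By Hilbert's Basis Theorem, some number $Q$ of initial Taylor coefficients of $h(\Phi_t(y))$ dominate the rest, with an unknown constant. The quotient of a late coefficient by the dominant one is then a bounded holomorphic function on a chart of a blow-up, and we estimate it by its mean value. The mean is not large, because an integer polynomial can be tiny only on a set of tiny volume. A direct estimate of this volume would cost $Q^N$ in the exponent. We avoid that cost by averaging along the flow, which replaces $Q$ derivatives of $h$ by $N$ of them. The resulting inequality improves its own hypothesis, and so bounds $Q$ as well.

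Section \ref{sec:back} contains the three estimates needed. Section \ref{sec:ode} proves theorem \ref{thm:ode} and corollary \ref{cor:sparse}, and section \ref{sec:few} proves theorem \ref{thm:few}.

\section{Mean Values, Small Values, and Wronskians}\label{sec:back}
We begin with a mean value inequality whose constant does not depend on the degree or the singularities of the underlying variety.

\begin{skoda}
(See \cite{skoda}.) Let $S$ be a positive current of bidimension $(N,N)$ on a ball $B(p,\rho)\subset\C^M$, with $dd^cS\geq0$. Then $r^{-2N}$ times the trace measure of $S$ on $B(p,r)$ is a non-decreasing function of $r\in(0,\rho)$. \qed
\end{skoda}

\begin{lemma}\label{lemma:mean}
Let $q,q_1,\ldots,q_Q\in\C[y_1,\ldots,y_N]$, and put $\Theta(y):=(y,q_1/q,\ldots,q_Q/q)$ where $q\neq0$. Suppose $q(y^*)\neq0$, and let $U:=\{y : q(y)\neq0,\ |\Theta(y)-\Theta(y^*)|<\rho\}$. If $G$ is holomorphic and bounded on $U$ and $\alpha>0$, then
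\[ |G(y^*)|^\alpha\leq\frac{N!}{\pi^N\rho^{2N}}\int_U|G|^\alpha\sum_{\mathfrak m}|\mathfrak m|^2\,dy, \]
where $\mathfrak m$ ranges over the $N\times N$ minors of the Jacobian matrix of $\Theta$ and $dy$ is Lebesgue measure on $\C^N$.
\end{lemma}

\noindent{\bf Proof:} Let $X$ be the Zariski closure of the image of $\Theta$, intersected with $B(\Theta(y^*),\rho)$. Then $\Theta$ identifies $U$ with the complement in $X$ of a nowhere dense analytic subset. Take a resolution of singularities $\tilde X\to X$. Since $G$ is bounded, it extends holomorphically to $\tilde X$, so $|G|^\alpha$ is plurisubharmonic there. Its push-forward $S=|G|^\alpha[X]$ is thus positive with $dd^cS\geq0$. Near $\Theta(y^*)$ the set $X$ is smooth and $G$ is continuous, so the trace measure of a ball of radius $r\to0$ is $(|G(y^*)|^\alpha+o(1))\pi^Nr^{2N}/N!$. Now apply monotonicity, and compute the volume element of $X$ by the Cauchy--Binet formula. \qed

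\medskip
Integrality enters only through the next estimate. Write $\|P\|$ for the sum of the absolute values of the coefficients of a polynomial $P$.

\begin{siegel}
A system of $M$ homogeneous linear equations in $M'\geq2M$ unknowns, with integer coefficients bounded by $B\geq1$, has a nonzero integer solution with entries bounded by $M'B$. \qed
\end{siegel}

\begin{lemma}\label{lemma:int}
Let $G_0,\ldots,G_s,P\in\Z[y_1,\ldots,y_N]$ have degree at most $\delta\geq1$ and norm at most $H\geq2$, with $G_0P\neq0$. Let $\Psi$ be the rational map whose $N$ components are $G_1/G_0,\ldots,G_s/G_0$ and some $N-s$ of the coordinates $y_i$. Put
\[ V:=\{y : |y|\leq H,\ G_0(y)\neq0,\ |G_j(y)|\leq|G_0(y)|\text{ for all }j\},\qquad K:=2(N+1)(3\delta)^N. \]
Then for $0<\alpha\leq1/K$ we have $\int_V|P|^{-\alpha}|\det D\Psi|^2\,dy\leq(\delta H)^{O(N)}$.
\end{lemma}

\noindent{\bf Proof:} We look for a nonzero $A\in\Z[z_1,\ldots,z_N,w]$ of degree at most $K$ with $A(\Psi,P)=0$. After multiplication by $G_0^K$, each monomial in $(\Psi,P)$ becomes an integer polynomial of degree at most $2\delta K$ and norm at most $H^{2K}$. There are thus at most $(3\delta K)^N/N!$ linear equations. The number of unknowns is at least $K^{N+1}/(N+1)!$, which is twice as large. Siegel's Lemma provides $A$ with $\|A\|\leq(K+1)^{2N+2}H^{2K}\leq(eH^2)^K$. Dividing by a power of $w$, we may assume that $A_0(z):=A(z,0)$ is nonzero.

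At points of $V$ where $|P|\leq1$, the relation gives $|A_0(\Psi)|\leq\|A\|H^K|P|$. Hence
\[ |P|^{-\alpha}\leq1+eH^3|A_0(\Psi)|^{-\alpha}\quad\text{on }V. \]
By B\'ezout's Theorem, a fiber of $\Psi$ has at most $\delta^N$ points with $\det D\Psi\neq0$. So our integral is at most $\delta^N$ times the integral of $1+eH^3|A_0|^{-\alpha}$ over the polydisc of radius $H$.

For $1\leq k\leq K$ and any $\zeta_i\in\C$, the inequality of the means gives
\[ \prod_{i=1}^k|z-\zeta_i|^{-\alpha}\leq\frac1k\sum_{i=1}^k|z-\zeta_i|^{-k\alpha}\leq1+\frac1k\sum_{i=1}^k|z-\zeta_i|^{-1}, \]
and the right side has integral at most $3\pi H^2$ over $|z|\leq H$. Integrating out one variable therefore replaces $A_0$ by its leading coefficient in that variable, at the cost of a factor $3\pi H^2$. After $N$ steps we are left with a nonzero integer. Thus $\int|A_0|^{-\alpha}\leq(3\pi H^2)^N$. \qed

\medskip
Our last estimate says that a small Wronskian forces all the maximal minors of the matrix of Taylor coefficients to be small.

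\begin{lemma}\label{lemma:wr}
Let $Q\geq\max\{2,s\}$ and $0<\beta\leq\frac12$. Let $\varphi_0,\ldots,\varphi_s$ be holomorphic and bounded by $1$ on $|\xi|\leq10$. Let $\mathcal M(\xi):=[\varphi_i^{(j)}(\xi)/j!]$, where $0\leq i\leq s$ and $0\leq j\leq Q$, and let $W_l$ be its minor with $i,j\leq l$. Then every maximal minor of $\mathcal M(0)$ has absolute value at most
\[ (Q/\beta)^{O(Q^2)}\max_{|\xi|\leq1}|W_s(\xi)|^{1-\beta}. \]
\end{lemma}

\noindent{\bf Proof:} We may assume that the $\varphi_i$ are linearly independent, so that no $W_l$ vanishes identically. For $|\xi|\leq9$ the rows of $\mathcal M(\xi)$ have norm at most $1$ by Parseval's identity. All its minors are then bounded by $1$, by Hadamard's inequality. Put $\eps_l:=\max_{|\xi|\leq1}|W_l|$, choose $k$ with $\eps_k$ minimal, and put $b:=1+\log(1/\eps_k)$.

By the Jensen and Borel--Carath\'eodory inequalities \cite[sec.\ 3.9]{tit}, for each $l$ there is a list of $O(b)$ roots $\zeta$ of $W_l$ such that $W_l'/W_l=\sum_\zeta(\xi-\zeta)^{-1}+O(b)$ on $|\xi|\leq1$. Choose a circle about $0$, with radius in $[\frac14,\frac12]$, whose distance from all these points is at least $1/O(Qb)$. Within half that distance of the circle we have $|W_l'/W_l|=O(Qb^2)$. So there is an $\eta\leq\frac14$, with $1/\eta=O(Qb^2)$, such that
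\[ \tfrac12\leq|W_l(\xi)/W_l(\xi_0)|\leq2 \]
for all $l$, all $\xi_0$ on the circle, and $|\xi-\xi_0|\leq\eta$.

Fix such a $\xi_0$. Let $w_l:=W_l\prod_{j\leq l}j!$ be the ordinary Wronskian $\mathrm{Wr}(\varphi_0,\ldots,\varphi_l)$, let $w_{-1}:=1$, and put $u_l:=w_lw_{l-2}/w_{l-1}^2$ for $l\geq1$. Jacobi's identity says that, for any $\varphi$, the quotients $\chi_i:=\mathrm{Wr}(\varphi_0,\ldots,\varphi_{i-1},\varphi)/w_i$ satisfy $\chi_i'=u_{i+1}\chi_{i+1}$. Subtract from $\varphi_l$ a linear combination of $\varphi_0,\ldots,\varphi_{l-1}$ so that the difference $\tilde\varphi_l$ vanishes to order at least $l$ at $\xi_0$. For $\varphi=\tilde\varphi_l$ we have $\chi_l=1$, and $\chi_i(\xi_0)=0$ for $i<l$. Therefore
\[ \tilde\varphi_l=w_0\int_{\xi_0}u_1\int_{\xi_0}u_2\cdots\int_{\xi_0}u_l. \]
On $|\xi-\xi_0|\leq\eta$ we have $|u_i|\leq16|u_i(\xi_0)|$. Since $w_0u_1\cdots u_l=l!\,W_l/W_{l-1}$ (with $W_{-1}:=1$), we obtain $|\tilde\varphi_l|\leq16^{l+1}|W_l(\xi_0)/W_{l-1}(\xi_0)|$ on this disc.

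Replacing each $\varphi_l$ by $\tilde\varphi_l$ does not change the maximal minors of the first $k+1$ rows of $\mathcal M$. By Cauchy's estimates, at $\xi_0$ these minors are at most
\[ (k+1)!\,(16^{k+1}\eta^{-Q})^{k+1}|W_k(\xi_0)|\leq(Qb)^{O(Q^2)}\eps_k. \]
The maximum principle gives the same bound at $0$. Laplace expansion along these rows extends it to the maximal minors of $\mathcal M(0)$. Finally, $b^\kappa e^{-\beta b}\leq(\kappa/\beta)^\kappa$ for $\kappa\geq1$, so
\[ b^\kappa\eps_k\leq e(\kappa/\beta)^\kappa\eps_k^{1-\beta}\leq e(\kappa/\beta)^\kappa\eps_s^{1-\beta}. \]
Taking $\kappa=O(Q^2)$ finishes the proof. \qed

\section{Dominant Coefficients and Descent: Proving Theorem \ref{thm:ode}}\label{sec:ode}
We keep the hypotheses of theorem \ref{thm:ode} and assume $h\neq0$. Put $E:=(Nd)^N$, and call a positive number {\bf tame} if it is at most $R^{E^{O(1)}}$. Let $h_j:=v^jh$, so that $h(\Phi_t(y))=\sum_j h_j(y)t^j/j!$.

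For $|y-y^0|\leq\frac1{2R}$ and $|t|\leq2$, Cauchy's estimates give a tame bound $B\geq1$ for $h\circ\Phi_t$, for its first partial derivatives in $y$, and for all minors of $D\Phi_t$. The function $t\mapsto\det D\Phi_t(y)$ has no roots and equals $1$ at $t=0$. Applying Harnack's inequality to $\log(B/|\det D\Phi_t|)$, we get
\begin{equation}\label{eq:det}
|\det D\Phi_t(y)|\geq B^{-2}\quad\text{for }|t|\leq1.
\end{equation}

\begin{dfn}
For $0<r\leq2$ put $\mu(y,r):=\sup_j|h_j(y)|r^j/j!$. We say that $y$ is {\bf $Q$-dominated at radius $r$} if this supremum is attained at some $j\leq Q$. \qed
\end{dfn}

The essential feature of the next lemma is that $D$ does not depend on $Q$.

\begin{lemma}\label{lemma:key}
There is an integer $D=E^{O(1)}$, with $D>N$ and depending only on $N$ and $d$, for which the following holds. Let $Q>N$ and $0<r\leq1$. Suppose that every point of a ball $B(y^*,\rho)\subset B(y^0,\frac1{2R})$ is $Q$-dominated at radius $r$. Then
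\[ \mu(y^*,2)\leq\mu(y^*,r)\,\exp\left(D\Big(Q^3+\log\frac{R}{r\rho}\Big)\right). \]
\end{lemma}

\noindent{\bf Proof:} We may assume $\mu(y^*,r)\neq0$.

{\bf Step 1: An integral involving only $N$ derivatives.} Let $0\leq s\leq N$. For $I=\{i_1<\cdots<i_s\}\subset\{1,\ldots,N\}$ put
\[ \Omega_I:=\det\big[h_j,\ \partial_{i_1}h_j,\ \ldots,\ \partial_{i_s}h_j\big]_{0\leq j\leq s},\qquad \omega_s:=\max_{|I|=s}|\Omega_I|,\qquad A_s:=\max_{j\leq s}|h_j|. \]
We claim that there is an $\alpha\in(0,1]$, depending only on $N$ and $d$ and with $1/\alpha=E^{O(1)}$, such that
\begin{equation}\label{eq:cheap}
\int_{|y|\leq R}\frac{\omega_s^{2-\alpha}}{A_s^{2s+2+\alpha}}\,dy\quad\text{is at most a tame number.}
\end{equation}
Divide the domain according to which $I$ and which $l\leq s$ attain the two maxima. We may ignore any $I$ for which $\Omega_I$ is the zero polynomial. On each remaining piece the integrand is $|\Omega_Ih_l|^{-\alpha}\,|\Omega_I/h_l^{s+1}|^2$. Up to sign, $\Omega_I/h_l^{s+1}$ is the Jacobian determinant of the map with components $h_j/h_l$ ($j\leq s$, $j\neq l$) and $y_i$ ($i\notin I$). The polynomials $h_0,\ldots,h_s$ and $P:=\Omega_Ih_l$ have integer coefficients, degree $(Nd)^{O(1)}$, and tame norm. So (\ref{eq:cheap}) follows from lemma \ref{lemma:int}.

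{\bf Step 2: The mean value.} Put $g_j:=r^jh_j/j!$, and choose $k\leq Q$ with $|g_k(y^*)|=\mu(y^*,r)$. Define $U$ as in lemma \ref{lemma:mean}, for the map
\[ \Theta(y):=\big(y,\ (g_j/g_k)_{j\leq Q,\,j\neq k}\big). \]
Then $U\subset B(y^*,\rho)$, and $|g_j/g_k|\leq1+\rho\leq2$ on $U$ for all $j\leq Q$. By domination,
\begin{equation}\label{eq:dom}
\mu(y,r)\leq2|g_k(y)|\quad\text{for }y\in U.
\end{equation}
Fix any $i\geq0$ and put $G:=2^ih_i/(i!\,g_k)$. By (\ref{eq:dom}) we have $|G|\leq2(2/r)^i$ on $U$, so lemma \ref{lemma:mean} applies to $G$. Inside the integral we use the other bound $|G|\leq B/|g_k|$, which comes from Cauchy's estimates and does not depend on $i$.

Each $N\times N$ minor of $D\Theta$ has the form $\pm\Delta/g_k^{s+1}$, where $0\leq s\leq N$,
\[ \Delta=\det\big[g_j,\ \partial_{i_1}g_j,\ \ldots,\ \partial_{i_s}g_j\big]_{j\in J}, \]
and $J\subset\{0,\ldots,Q\}$ has $s+1$ elements and contains $k$. There are at most $2^{N+Q}$ such minors. Taking the supremum over $i$, we obtain
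\begin{equation}\label{eq:mean}
\left(\frac{\mu(y^*,2)}{\mu(y^*,r)}\right)^\alpha\leq\frac{N!\,B}{\rho^{2N}}\sum_\Delta\int_U\frac{|\Delta|^2}{|g_k|^{2s+2+\alpha}}\,dy.
\end{equation}

{\bf Step 3: Averaging along the flow.} Fix $\Delta$ and $y\in U$, and write $t=r\xi/10$. Apply lemma \ref{lemma:wr}, with $\beta=\alpha/2$, to
\[ \varphi_0(\xi):=B^{-1}h(\Phi_t(y)),\qquad \varphi_l(\xi):=B^{-1}\partial_{i_l}(h\circ\Phi_t)(y)\quad(1\leq l\leq s). \]
The minor of $\mathcal M(0)$ with columns $J$ equals $B^{-s-1}10^{-\sum_{j\in J}j}\Delta(y)$. Since $\partial_t^j(h\circ\Phi_t)=h_j\circ\Phi_t$, the chain rule and the Cauchy--Binet formula give $|W_s(\xi)|\leq2^NB\,\omega_s(\Phi_t(y))$. The function $|W_s|^{2-\alpha}$ is subharmonic, so its maximum on $|\xi|\leq1$ is at most its integral over $|\xi|\leq2$. Hence
\begin{equation}\label{eq:num}
|\Delta(y)|^2\leq(Q/\alpha)^{O(Q^2)}R^{E^{O(1)}}\int_{|\xi|\leq2}\omega_s(\Phi_t(y))^{2-\alpha}\,d\xi,
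\end{equation}
where $d\xi$ is area measure.

We next bound the denominator from below. For $|\xi|\leq2$ we have $|t|\leq r/5$, so
\[ \frac{|h_j(\Phi_t(y))|}{j!}\leq\sum_{i\geq j}\binom ij\frac{|h_i(y)|}{i!}|t|^{i-j}\leq\mu(y,r)\,r^{-j}\left(\tfrac54\right)^{j+1}. \]
Together with (\ref{eq:dom}), this yields
\begin{equation}\label{eq:den}
A_s(\Phi_t(y))\leq2\,N!\,(2/r)^{N+1}|g_k(y)|.
\end{equation}

Insert (\ref{eq:num}) and (\ref{eq:den}) into (\ref{eq:mean}), and integrate over $y$ first. For each $\xi$ the map $\Phi_t$ is injective, by uniqueness of trajectories, and it sends $U$ into the ball $|y|\leq R$. Changing variables and using (\ref{eq:det}), we reduce to the integral (\ref{eq:cheap}). Therefore
\[ \left(\frac{\mu(y^*,2)}{\mu(y^*,r)}\right)^\alpha\leq(Q/\alpha)^{O(Q^2)}\left(\frac R{r\rho}\right)^{E^{O(1)}}. \]
Since $1/\alpha=E^{O(1)}$, the lemma follows. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm:ode}:} For $k\geq1$ put $r_k:=\exp(-2^k)$, and let $B_k$ be the open ball about $y^0$ of radius $(1-2^{-k})/(2R)$. Let $\mathrm{Dom}(k,Q)$ be the statement that every point of $B_k$ is $Q$-dominated at radius $r_k$.

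We first show that there is some $Z>N$ such that $\mathrm{Dom}(k,Z)$ holds for all large $k$. By Hilbert's Basis Theorem, there is a $Z>N$ with $h_{Z+1}$ in the ideal $(h_0,\ldots,h_Z)$. The vector $(h_0,\ldots,h_Z)\circ\Phi_t(y)$ then satisfies a linear differential equation whose coefficients are bounded uniformly for $|y-y^0|\leq\frac1{2R}$ and $|t|\leq1$. The inequalities of Gronwall and Cauchy give a constant $C_0$, independent of $y$ and $j$, with $|h_j(y)|/j!\leq C_0\max_{i\leq Z}|h_i(y)|/i!$. So every such $y$ is $Z$-dominated at each radius $r\leq\min\{1,1/C_0\}$. We will need no estimate for $Z$ or $C_0$.

Now suppose that $\mathrm{Dom}(k,Q)$ holds, where $Q>N$ and $2^k\geq Q^3+2\log R$. For $y\in B_{k-1}$, lemma \ref{lemma:key} with $\rho=2^{-k}/(2R)$ gives
\begin{equation}\label{eq:step}
\mu(y,2)\leq\mu(y,r_k)\exp(3D\,2^k).
\end{equation}
If the $h_j(y)$ are not all zero, then for $j>6D$ we get
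\[ \frac{|h_j(y)|}{j!}\,r_{k-1}^j\leq\mu(y,r_k)\exp\big((6D-j)2^{k-1}\big)<\mu(y,r_{k-1}). \]
Thus $\mathrm{Dom}(k-1,6D)$ holds.

Taking $Q=Z$, we conclude that $\mathrm{Dom}(k,6D)$ holds for all large $k$. Taking $Q=6D$, we then descend to the least $k_0$ with $2^{k_0}\geq(6D)^3+2\log R$. At $k=k_0$ and $y=y^0$, inequality (\ref{eq:step}) reads
\[ \mu(y^0,2)\leq e^M\mu(y^0,r_{k_0}),\qquad M:=3D\,2^{k_0}=E^{O(1)}\log R. \]
Let $f(t):=h(\Phi_t(y^0))$, and let $t_0$ maximize $|f|$ on $|t|\leq\frac1{10}$. Cauchy's estimates give $\mu(y^0,r_{k_0})\leq|f(t_0)|$. On the other hand, $|f|\leq4\mu(y^0,2)$ on $|t|\leq\frac32$. If $f$ is not identically zero, Jensen's formula for the discs about $t_0$ of radii $1.1$ and $1.4$ shows that $f$ has $O(M)$ roots in $|t|\leq1$. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor:sparse}:} Regard the $m$ coefficients, and one more quantity $\tau$, as variables with derivative $0$, and replace $v$ by $\tau v$. The new data have $p+1$ variables, degree at most $d+2$, and coefficients $0$ and $1$. Start at any point of $\gamma$, with $\tau=1/(100md)$, and take $R=1000pd$. While all coordinates are at most $1+\frac1{d+2}$ in absolute value, each moves with speed at most $em|\tau|$. So trajectories starting within $1/R$ of our point stay in this polydisc for $|t|\leq2$, and theorem \ref{thm:ode} applies. It bounds the number of roots of $h\circ\gamma$ in any interval of length $1/(100md)$ by $(pd)^{O(p)}$. \qed

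\section{Exponential Coordinates and Schottky Discs: Proving Theorem \ref{thm:few}}\label{sec:few}
We will cover the moderate roots by a few arcs, and turn each arc into a trajectory. The following classical result keeps the number of arcs polynomial in $T$.

\begin{schottky}
(See \cite{ahlfors}.) If $\varphi$ is holomorphic on the unit disc and omits the values $0$ and $1$, then $\log|\varphi(\xi)|\leq3(7+\log^+|\varphi(0)|)$ for $|\xi|\leq\frac12$. \qed
\end{schottky}

\noindent{\bf Proof of Theorem \ref{thm:few}:} Put $L:=T+n\log(nm)$ and substitute $x_l=e^{z_l}$. Cover the box by at most $(2T+1)^n$ translates of $[-1,1]^n$. After translating $z$ and scaling the equations, it suffices to count roots in $[-1,1]^n$ when $\max_j|c_{ij}|=1$ for each $i$. At each moderate root, some $(n-1)\times(n-1)$ minor of $[\partial f_i/\partial z_l]$ is then at least $e^{-T-n}\geq e^{-3L}$ in absolute value.

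Write $z=(z_1,w)$ and $F_0:=(f_1,\ldots,f_{n-1})$. For a map $G$ into $\C^{n-1}$, put $J_G:=\det(\partial G/\partial w)$. At the cost of a factor $n^2$, we need only count the isolated roots $\zeta\in[-1,1]^n$ with $|J_{F_0}(\zeta)|\geq e^{-3L}$. In what follows, ``root'' means a root of this kind.

{\bf Step 1: Stability.} Let $\cP\subset\C^n$ be the polydisc of radius $e^{25}$. We consider only holomorphic maps within distance $1$ of $F_0$ on $\cP$. On $\frac34\cP$ their first and second partial derivatives are $O(m)$, so the minors of their Jacobian matrices are $e^{O(L)}$. The contraction proof of the Implicit Function Theorem therefore gives $0<\eps<\eta<1$, with $\log(1/\eps)=O(L)$, for which the following holds.
\begin{itemize}
\item[$(\star)$] Suppose $|G-\hat G|\leq\eps$ on $\cP$, and $(z_1,w)\in\frac12\cP$ is a zero of $G$ where $|J_G|\geq e^{-40L}$. Then for $|z_1'-z_1|\leq\eps$, the map $\hat G(z_1',\cdot)$ has exactly one zero $w'$ with $|w'-w|<\eta$. Moreover $|w'-w|<\eta/2$ and $|J_{\hat G}(z_1',w')|\geq\frac12|J_G(z_1,w)|$.
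\end{itemize}

{\bf Step 2: The arcs.} Truncate the Taylor series of $F_0$ and perturb the result generically. This gives a polynomial map $P$ of degree $K=O(L)$, with $K\geq2$ and $|P-F_0|\leq\eps/2$ on $\cP$. Its zero set $\cC$ is a smooth irreducible curve, the projection $z_1:\cC\to\C$ is finite of degree $K^{n-1}$, and $J_P$ and the coordinates of $w$ are non-constant on $\cC$. Let $S\subset\C$ be the projection of the set of points of $\cC$ where $J_P$, or a coordinate of $w$, equals $0$ or $1$. By B\'ezout's Theorem, $\#S\leq4nK^n$. Put
\[ \rho(z_1):=\max\left\{\eps,\ \tfrac12\min\{1,\mathrm{dist}(z_1,S)\}\right\}. \]

Let $\zeta$ be a root. By $(\star)$ there is a $\zeta'\in\cC$ with the same first coordinate, with $|\zeta'-\zeta|<\eta/2$ and $|J_P(\zeta')|\geq e^{-4L}$. We claim that the branch $w=\psi(z_1)$ of $\cC$ through $\zeta'$ is holomorphic on the disc $|z_1-\zeta_1|<\rho(\zeta_1)$, lies in $\frac12\cP$, and satisfies $|J_P|\geq e^{-40L}$. If $\rho(\zeta_1)=\eps$, this follows from $(\star)$. Otherwise the projection is an unramified covering over the disc of twice this radius, and $1/J_P$ and the coordinates of $\psi$ omit $0$ and $1$ there. Schottky's Theorem then bounds them on the smaller disc by $e^{3(7+4L)}$ and $e^{24}$ respectively, which proves the claim.

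The function $\rho$ is $\frac12$-Lipschitz, and $\int_{-1}^1dz_1/\rho(z_1)=O(nK^nL)$. So $[-1,1]$ can be cut into $O(nK^nL)$ intervals, each of length at most a quarter of the minimum of $\rho$ on it. Put two roots in the same class if their first coordinates lie in the same interval and their branches $\psi$ agree over it. There are $O(nK^{2n}L)$ classes.

Fix a class and a root $\zeta$ in it, with branch $\psi$, and put $\rho:=\rho(\zeta_1)$. By $(\star)$, for any $\hat G$ within $\eps$ of $P$, the zeros of $\hat G$ in the tube
\[ \{(z_1,w) : |z_1-\zeta_1|<\rho,\ |w-\psi(z_1)|<\eta\} \]
form a single holomorphic graph, on which $|J_{\hat G}|\geq e^{-41L}$. For $\hat G=F_0$, every root of our class lies on the part of this graph where $|z_1-\zeta_1|\leq\rho/4$.

{\bf Step 3: The vector field.} Take as variables the $z_l$, the exponents $a_{jl}$, new symbols $u_{ij}$ standing for the terms $c_{ij}e^{a_j\cdot z}$, and two more symbols $q$ and $\tau$. Let $\Xi$ be the vector of signed maximal minors of the $(n-1)\times n$ matrix $[\sum_ja_{jl}u_{ij}]_{i<n,\,l\leq n}$. Choose the signs so that $\Xi$ lies in the kernel of this matrix and $\Xi_1$ represents $J_{F_0}$. Define $v$ by
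\[ \dot z=\tau q\,\Xi,\qquad \dot u_{ij}=\tau q\,(a_j\cdot\Xi)\,u_{ij},\qquad \dot a_{jl}=\dot\tau=0,\qquad \dot q=-q^2\sum_{i,j}\frac{\partial\Xi_1}{\partial u_{ij}}\,\dot u_{ij}, \]
and put $h:=\sum_ju_{nj}$. These are integer polynomials in $N=2nm+n+2$ variables, of degree $O(n)$ and with coefficients $e^{O(L)}$. Let $y^0$ be the point with $z=\zeta$, the actual exponents, the actual values of the terms at $\zeta$, $q=1/J_{F_0}(\zeta)$, and $\tau=\rho/4$.

We check the hypothesis of theorem \ref{thm:ode} with $R=e^{CL}$, for a large absolute constant $C$. Let $(\hat z,\hat a,\hat u,\hat q,\hat\tau)$ be within $1/R$ of $y^0$, and put
\[ \hat G_i(z):=\sum_j\hat u_{ij}\big(e^{\hat a_j\cdot(z-\hat z)}-1\big)\quad(i<n),\qquad \kappa:=\frac1{\hat q}-J_{\hat G}(\hat z). \]
For large $C$, the map $\hat G$ is within $\eps$ of $P$ on $\cP$, its zero $\hat z$ lies in the tube, and $|\kappa|\leq e^{-41L}/10$. Along the graph $\hat G=0$, solve the scalar equation
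\[ \dot z_1=\hat\tau\,\frac{J_{\hat G}}{J_{\hat G}+\kappa},\qquad z_1(0)=\hat z_1. \]
Its right side has absolute value at most $\rho/3$, so the solution exists and stays in the disc for $|t|\leq2$. Setting $u_{ij}=\hat u_{ij}e^{\hat a_j\cdot(z-\hat z)}$ and $q=1/(J_{\hat G}+\kappa)$ gives the trajectory of $v$ through our initial point. Its coordinates are $e^{O(L)}$, with a constant independent of $C$. The hypothesis is therefore satisfied.

The trajectory through $y^0$ runs along the graph $F_0=0$ with $z_1=\zeta_1+\rho t/4$, and $h=f_n$ on it. It is real for real $t$, so $h$ does not vanish identically on it, because $\zeta$ is isolated. By theorem \ref{thm:ode}, our class contains at most $(nm)^{O(nm)}L$ roots. The total number of isolated $T$-moderate roots is thus at most
\[ (2T+1)^n\cdot n^2\cdot O(nK^{2n}L)\cdot(nm)^{O(nm)}L=(nm)^{O(nm)}\,T^{O(n)}.\quad\blacksquare \]

\begin{thebibliography}{99}
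\footnotesize
\bibitem{ahlfors} L.~V. Ahlfors, {\it An extension of Schwarz's lemma}, Trans. Amer. Math. Soc. 43 (1938), 359--364.
\bibitem{sharp} T. Bickerton, J. Harrison, O. Hornakova, D. Le-Mar, A. Natarajan, and N. Potter, {\it Parameterwise sharpness of Khovanskii's Bezout-type bound for Pfaffian functions}, arXiv:2606.24373.
\bibitem{bihan} F. Bihan, {\it Polynomial systems with $\binom{n+k}{n}$ positive solutions}, arXiv:2612.02674.
\bibitem{bs} F. Bihan and F. Sottile, {\it New fewnomial upper bounds from Gale dual polynomial systems}, Mosc. Math. J. 7 (2007), 387--407.
\bibitem{density} G. Binyamini, {\it Density of algebraic points on Noetherian varieties}, Geom. Funct. Anal. 29 (2019), 72--118.
\bibitem{logn} G. Binyamini, {\it Log-Noetherian functions}, arXiv:2405.16963.
\bibitem{salant} G. Binyamini and Y. Salant, {\it Sharp zero estimates for trajectories of polynomial vector fields}, arXiv:2609.24148.
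\bibitem{fy} J.-P. Fran\c{c}oise and Y. Yomdin, {\it Bernstein inequalities and applications to analytic geometry and differential equations}, J. Funct. Anal. 146 (1997), 185--205.
\bibitem{gab} A. Gabrielov, {\it Multiplicity of a zero of an analytic function on a trajectory of a vector field}, The Arnoldfest, Fields Inst. Commun. 24 (1999), 191--200.
\bibitem{gk} A. Gabrielov and A. Khovanskii, {\it Multiplicity of a Noetherian intersection}, Amer. Math. Soc. Transl. Ser. 2, 186 (1998), 119--130.
\bibitem{few} A.~G. Khovanskii, {\it Fewnomials}, Transl. Math. Monogr. 88, Amer. Math. Soc., 1991.
\bibitem{kpt} P. Koiran, N. Portier, and S. Tavenas, {\it A Wronskian approach to the real $\tau$-conjecture}, J. Symbolic Comput. 68 (2015), 195--214.
\bibitem{lrw} T.-Y. Li, J.~M. Rojas, and X. Wang, {\it Counting isolated roots of trinomial systems in the plane and beyond}, arXiv preprint, August 2000.
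\bibitem{ny} D. Novikov and S. Yakovenko, {\it Trajectories of polynomial vector fields and ascending chains of polynomial ideals}, Ann. Inst. Fourier 49 (1999), 563--609.
\bibitem{polya} G. P\'olya, {\it On the mean-value theorem corresponding to a given linear homogeneous differential equation}, Trans. Amer. Math. Soc. 24 (1922), 312--324.
\bibitem{skoda} H. Skoda, {\it Prolongement des courants, positifs, ferm\'es de masse finie}, Invent. Math. 66 (1982), 361--376.
\bibitem{tit} E.~C. Titchmarsh, {\it The Theory of the Riemann Zeta-Function}, 2nd ed., Oxford University Press, 1986.
\bibitem{ww} M. Wang and J. Wang, {\it Positive roots of fewnomial systems: unified lower and upper bounds, and a sharp bivariate five-monomial bound}, arXiv:2612.11382.
\end{thebibliography}

\end{document}
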